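\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=28mm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\gH}{\mathfrak H}
\newcommand{\sM}{\mathsf M}
\newcommand{\sB}{\mathsf B}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\allowdisplaybreaks

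\title[Quantum dynamics of bright solitons]{Many-body quantum dynamics of bright solitons: lifetime of the condensate and dissociation of breathers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ bosons on the line with an attractive contact interaction of strength $1/N$. Initially they are condensed in a state which contains solitons of the focusing cubic Schr\"odinger equation. We describe the solitons in the many-body evolution for all times $t\ll N$, whereas the known derivations of this equation reach times of order $\log N$. The solitons move classically, but their eigenvalues are random. The fluctuations have size $N^{-1/2}$, and their law is determined by the Bogoliubov excitations of the initial state. Consequently, complete condensation is lost at times of order $\sqrt N$, and this is sharp for multi-soliton data. For $\sqrt N\ll t\ll N$, every breather has split into single solitons. No smallness assumption is needed.
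\end{abstract}

\maketitle

\section{Introduction}

When a Bose--Einstein condensate is confined to a thin waveguide and the interaction is made attractive, the atoms bind into bright solitons. This was observed in 2002 \cite{Kh,St}. Bound states of several solitons, called breathers, have been produced more recently \cite{Luo}. These objects live much longer than their natural time scale, so a microscopic theory of them has to deal with long times.

The standard model is the attractive Lieb--Liniger Hamiltonian
\begin{equation}\label{eq:H}
H_N=\sum_{j=1}^N-\partial_{x_j}^2-\frac2N\sum_{1\le j<k\le N}\delta(x_j-x_k)
\end{equation}
on the bosonic space $\gH^N=\bigotimes^N_{\rm sym}L^2(\R)$. Every other negative coupling constant is reduced to this one by a dilation. We study $\Psi_N(t)=e^{-itH_N}\Psi_N(0)$ through its reduced density matrices $\gamma^{(k)}_{\Psi_N(t)}$, normalized to have trace one. If $\Psi_N(0)$ is condensed in $\varphi$, then one expects $\Psi_N(t)$ to be condensed in the solution of the nonlinear Schr\"odinger equation (NLS)
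\begin{equation}\label{eq:NLS}
i\partial_tu=-u''-2|u|^2u,\qquad u(0)=\varphi .
\end{equation}

For fixed $t$ this is well understood. The one-dimensional NLS was derived by Adami, Golse and Teta \cite{AGT} in the defocusing case, and by Chen and Holmer \cite{CH} in the focusing case. Nam and Napi\'orkowski \cite{NN} obtained a norm approximation, with fluctuations described by Bogoliubov theory, for the potentials $N^{\beta}w(N^\beta x)$ and all $\beta>0$. The contact interaction was treated by Ammari and Breteaux \cite{AB} and by Rosenzweig \cite{Ro}. See \cite{BDN,Re} for later progress in two dimensions. The available error bounds grow at least exponentially in time, so they reach at most $t\sim\log N$. Longer times are accessible when the condensate disperses \cite{DL} or is homogeneous \cite{BBM}. A soliton has neither property.

In fact, the NLS is not expected to be correct for all times. Lai and Haus \cite{LH,HL} found that the position and the phase of a quantum soliton spread. It was predicted in \cite{YMHO,Mar}, from small-$N$ Bethe ansatz computations and from linearized theory, that quantum fluctuations make a breather fall apart, although it is an exact periodic solution of \eqref{eq:NLS}. A different fate, namely one soliton surrounded by free atoms, was conjectured in \cite{WC}. To our knowledge, there is no rigorous result on this question.

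In the present paper we determine the effective dynamics of the solitons for all $t\ll N$, for initial data of any size. Their Zakharov--Shabat eigenvalues $z_j$ have to be replaced by the random numbers $z_j+\zeta_j/\sqrt N$. This has no effect for $t\ll\sqrt N$. At $t\sim\sqrt N$ it fragments the condensate, and for $t\gg\sqrt N$ it separates all the solitons. In particular, we confirm the prediction of \cite{YMHO,Mar}, including the value of the variance.

The difficulty is that the usual error $N^{-1/2}$ per unit time is of order one exactly when the effect appears. We avoid this error in two steps. First, we decompose $\Psi_N$ into solutions in which the eigenvalues are known with a precision far below $N^{-1/2}$. Second, we construct bounded observables which measure the position and the phase of each soliton. On such solutions they change by only $o(1/t)$ per unit time.

The precise statement is given in the next section.

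\section{Main result}\label{sec:main}

\subsection*{Scattering data.} For $u\in L^2(\R)$ and $\lambda\in\C_+=\{\Im\lambda>0\}$, consider the Zakharov--Shabat system \cite{ZS}
\begin{equation}\label{eq:ZS}
Y'=\Big(-\frac{i\lambda}2\sigma_3+\sM\Big)Y,\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad \sM=\begin{pmatrix}0&-\overline u\\u&0\end{pmatrix}.
\end{equation}
Its Jost solutions $Y_1=e^{-i\lambda x/2}L$ and $Y_2=e^{i\lambda x/2}R$ are normalized by $L(-\infty)=(1,0)$ and $R(+\infty)=(0,1)$. We write $L=(\alpha_1,\beta_1)$ and $R=(\alpha_2,\beta_2)$. The function $A(\lambda;u)=\det(Y_1,Y_2)$ is analytic in $\lambda$ and bounded by one. Its zeros are the \emph{eigenvalues} of $u$. At an eigenvalue we have $Y_1=cY_2$, and $c\ne0$ is the \emph{norming constant}. The canonical factorization reads
\begin{equation}\label{eq:fact}
A(\lambda;u)=\prod_{z}\frac{\lambda-z}{\lambda-\overline z}\,\exp\Big(-i\int_\R\frac{\dd\rho_u(k)}{\lambda-k}\Big),
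\end{equation}
where $z$ runs over the eigenvalues. The finite measure $\rho_u\ge0$ describes the radiation.

Given distinct $\lambda_1,\dots,\lambda_J\in\C_+$ and nonzero $c_1,\dots,c_J$, there is a unique function with these eigenvalues and norming constants and with squared $L^2$ norm $\sum_j2\Im\lambda_j$. It is the \emph{multi-soliton} $S(\lambda_j,c_j)$, and $t\mapsto S(\lambda_j,c_je^{-i\lambda_j^2t})$ solves the NLS. For $J=1$,
$$
S(\xi+i\eta,c)(x)=\eta\sech(\eta x-\log|c|)\,e^{i\xi x+i\arg c}.
$$
This soliton has mass $2\eta$ and velocity $2\xi$. Eigenvalues with equal real parts form a breather.

We always assume that
\begin{equation}\label{eq:ass}
\begin{aligned}
&\varphi\in H^1(\R),\quad x\varphi\in L^2(\R),\quad \|\varphi\|=1,\quad \rho:=\rho_\varphi\text{ has no atoms},\\
&A_\varphi:=A(\cdot\,;\varphi)\text{ has }J\text{ zeros }z_j=\xi_j+i\eta_j,\ \text{all simple},\quad 1\le J<\infty .
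\end{aligned}
\end{equation}
If $A_\varphi$ has no real zero, then it has finitely many zeros and $\rho$ has no atoms. This property and the simplicity of the zeros are generic \cite{BC}. The $\xi_j$ may coincide. From now on $c_j$ denote the norming constants of $\varphi$. The radiation shifts the solitons through the factors
$$
\kappa_j=\exp\Big(-i\int_\R\frac{\sgn(k-\xi_j)}{z_j-k}\dd\rho(k)\Big).
$$

\subsection*{Initial fluctuations.} Let $Q=1-\proj\varphi$. Let $\Phi=(\psi_n)_{n\ge0}$ be a unit vector in the bosonic Fock space over $QL^2(\R)$, with $\langle\Phi,{\rm d}\Gamma(1-\partial^2+x^2)\Phi\rangle<\infty$. As in \cite{NN}, the initial state is
\begin{equation}\label{eq:init}
\Psi_N(0)=C_N\sum_{n=0}^N\varphi^{\otimes(N-n)}\otimes_s\psi_n,
\end{equation}
where $C_N\to1$ is the normalization. Linearizing the $j$-th eigenvalue at $\varphi$ and quantizing gives the operator
\begin{equation}\label{eq:zeta}
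\zeta_j=a^*(Qf_j)+a(Qg_j),\qquad f_j=\frac{\beta_1\beta_2}{A_\varphi'(z_j)},\quad \overline{g_j}=\frac{\alpha_1\alpha_2}{A'_\varphi(z_j)} .
\end{equation}
Here $a^*,a$ are the creation and annihilation operators, and the Jost solutions are those of $\varphi$ at $z_j$. We will see that the real and imaginary parts of all the $\zeta_j$ commute. Their joint distribution in the state $\Phi$ defines a random vector $\zeta\in\C^J$. It is Gaussian if $\Phi$ is quasi-free, in particular if $\Psi_N(0)=\varphi^{\otimes N}$.

\subsection*{Main result.} Our description of the dynamics is the following.

\begin{theorem}[Random soliton dynamics]\label{thm:main}
Assume \eqref{eq:ass} and \eqref{eq:init}. Let $0\le t_N=o(N)$, and if $\rho\neq0$ assume also that $t_N\to\infty$. Then there are random vectors $\zeta^N\in\C^J$ and random functions $r_N\in L^2(\R)$ such that
$$
\zeta^N\to\zeta\ \text{ in law},\qquad \|r_N\|_{L^\infty}\to0\ \text{ and }\ \|r_N\|^2\to\rho(\R)\ \text{ in probability},
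$$
and such that for every $k\ge1$,
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\Tr\Big|\gamma^{(k)}_{\Psi_N(t_N)}-\E\proj{(S_N+r_N)^{\otimes k}}\Big|=0 .
\end{equation}
Here $S_N$ is the multi-soliton
$$
S_N=S\big(\lambda_j,\ \kappa_jc_je^{-i\lambda_j^2t_N}\big),\qquad \lambda_j=z_j+\frac{\zeta^N_j}{\sqrt N}.
$$
If $\rho=0$, then we can take $r_N=0$.
\end{theorem}

On the event $|\zeta^N|>N^{1/4}$, whose probability tends to zero, we put $S_N=0$.

\begin{corollary}[Lifetime of the condensate and dissociation]\label{cor}
In the setting of Theorem \ref{thm:main}, the following holds.
\begin{itemize}
\item[(i)] If $\rho=0$ and $t_N/\sqrt N\to\tau\in[0,\infty)$, then \eqref{eq:main} holds with $S_N+r_N$ replaced by
$$
S\big(z_j,\ c_je^{2\eta_j\tau\zeta_j}e^{-iz_j^2t_N}\big).
$$
For $\tau=0$ this is the solution $u(t_N)$ of \eqref{eq:NLS}.
\item[(ii)] If $\liminf t_N/\sqrt N>0$, then complete condensation fails: the operator norm satisfies $\limsup\|\gamma^{(1)}_{\Psi_N(t_N)}\|<1$.
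\item[(iii)] If $t_N/\sqrt N\to\infty$, then $\limsup\|\gamma^{(1)}_{\Psi_N(t_N)}\|\le\rho(\R)$. Moreover, there are random $X_j$ and $\theta_j$ such that, in probability,
$$
\Big\|S_N-\sum_j\eta_j\sech\big(\eta_j(x-X_j)\big)e^{i\xi_jx+i\theta_j}\Big\|\to0,\qquad |X_j-X_l|\to\infty\quad(j\ne l).
$$
The vector $\big(\sqrt N(X_j/t_N-2\xi_j)\big)_j$ converges in law to $2\Re\zeta$, which has a density on $\R^J$.
\end{itemize}
\end{corollary}

\begin{remark} Let us comment on these statements.
\begin{itemize}
\item[(1)] For multi-soliton data and $t_N=o(N)$, the NLS describes the density matrices if and only if $t_N=o(\sqrt N)$. For $t_N\gg\sqrt N$, no one-body state is macroscopically occupied.

\item[(2)] The function $\varphi(x)=\frac14\sech(x/8)$ generates the breather of Satsuma and Yajima \cite{SY}. It has $\rho=0$, $z_1=i/8$ and $z_2=3i/8$. Its eigenfunctions are explicit, and \eqref{eq:zeta} gives $\Re(\zeta_1-\zeta_2)=a^*(h)+a(h)$ with
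$$
h(x)=\frac i8\big(\sech(x/8)-3\sech^3(x/8)\big)\tanh(x/8),\qquad \|h\|^2=\frac{23}{420}.
$$
Thus $\varphi^{\otimes N}$ splits into two solitons with $N/4+o(N)$ and $3N/4+o(N)$ particles. Their relative velocity is asymptotically Gaussian with variance $23/(105N)$. This is the value predicted in \cite{Mar}.

\item[(3)] Replace $-2\delta$ in \eqref{eq:H} by a potential $N^\beta w(N^\beta x)$ as in \cite{NN}, with $w$ even, $\int w=-2$ and $\int(1+|x|)|w|<\infty$. By Duhamel's formula and \eqref{eq:delta} below, the squared distance between the two evolutions is at most $CtN^{1-\beta/2}$. Hence our results hold for these potentials if in addition $t_N=o(N^{\beta/2-1})$. This includes the scale $\sqrt N$ for $\beta>3$, and it is no restriction for $\beta\ge4$.

\item[(4)] We determine only the mass of the radiation $r_N$ and show that it is uniformly small. We do not prove that it stays coherent. We also make no claim about times of order $N$ or longer.
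\end{itemize}
\end{remark}

For the classical equation, the long-time asymptotics with shifts of the type $\kappa_j$ is known from \cite{ZS,BJM}. It is not used here, since it does not apply uniformly to the random fields that we meet. We do use several known tools. The conserved quantization of $A$ comes from the quantum inverse scattering method \cite{KBI}. The linearized eigenvalue fluctuations appear in the physics literature \cite{HL,Mar}. We also use the Wick calculus of \cite{AN}, the quantitative de Finetti theorem \cite{CKMR,LNR}, and the treatment of Liouville equations by a superposition principle as in \cite{AL}.

\medskip
\noindent{\bf Conventions.} We write $\hbar=1/N$, $p=-i\partial_x$, $T_yu=u(\cdot+y)$ and $\cE(u)=\int(|u'|^2-|u|^4)$. We pass to subsequences without changing notation. We will often apply a deterministic lemma to random objects. If its hypotheses hold in probability, with boundedness meaning tightness, then so does its conclusion. Indeed, otherwise we could select sample points along a subsequence which contradict the lemma.

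\medskip
\noindent{\bf Organization of the paper.} Section \ref{sec:ZS} contains the classical analysis, and in Section \ref{sec:Wick} we quantize the scattering data. The decomposition of $\Psi_N$ is constructed in Section \ref{sec:fluct}, and the motion of the solitons is determined in Section \ref{sec:motion}. We prove Theorem \ref{thm:main} for $\rho=0$ in Section \ref{sec:proof0}, together with the corollary. The radiation is handled in Section \ref{sec:proof1}.

\section{Zakharov--Shabat system}\label{sec:ZS}

We start with standard facts; see \cite{FT,KT1}. Iterating \eqref{eq:ZS} gives
\begin{equation}\label{eq:series}
\begin{aligned}
\alpha_1(x)&=\sum_{n\ge0}(-1)^n\int_{x_1<y_1<\dots<x_n<y_n<x}\ \prod_{i=1}^nu(x_i)\overline{u(y_i)}e^{i\lambda(y_i-x_i)},\\
\beta_1(x)&=\int_{-\infty}^xe^{i\lambda(x-y)}u(y)\alpha_1(y)\dd y,
\end{aligned}
\end{equation}
and mirror formulas for $R$. We have $A=\alpha_1(+\infty)=\beta_2(-\infty)$ and $|L|,|R|\le1$. These functions are analytic in $\lambda$ and Lipschitz in $u$ on balls of $L^2$. A solution $Y$ for which $e^{i\lambda x/2}Y$ is bounded at $-\infty$ is a multiple of $Y_1$, and similarly for $Y_2$.

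The function $A$ is invariant under translations and phase rotations of $u$. A norming constant at $z$ satisfies $c(e^{i\theta}T_yu)=e^{i\theta+izy}c(u)$. Multiplying $u$ by $e^{-isx}$ shifts the spectral data by $-s$ and preserves the norming constants.

The gradient of $A$ is $\partial_{\bar u}A=-\beta_1\beta_2$, $\partial_uA=-\alpha_1\alpha_2$. With the bracket $\{F,G\}=\int(\partial_uF\,\partial_{\bar u}G-\partial_{\bar u}F\,\partial_uG)$ we have
\begin{equation}\label{eq:poisson}
\{A(\lambda),A(\mu)\}=\{A(\lambda),\overline{A(\mu)}\}=0 .
\end{equation}
Indeed, the two integrands are multiples of the $x$-derivatives of $\det(L(\lambda),L(\mu))\det(R(\lambda),R(\mu))$ and of $\langle L(\mu),L(\lambda)\rangle\langle R(\mu),R(\lambda)\rangle$. Each of these has equal limits at $\pm\infty$.

Along Schwartz solutions of the NLS,
\begin{equation}\label{eq:lax}
\partial_tY_1=\Big(\sB-\frac{i\lambda^2}2\Big)Y_1,\quad \partial_tY_2=\Big(\sB+\frac{i\lambda^2}2\Big)Y_2,\quad
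\sB=\frac{i\lambda^2}2\sigma_3-\lambda\sM+i\begin{pmatrix}-|u|^2&\overline{u'}\\u'&|u|^2\end{pmatrix}.
\end{equation}
In particular, $A$ is conserved.

Finally, for $u\in H^1$ and $s\in\R$ we have the trace formulas
\begin{equation}\label{eq:trace}
\begin{aligned}
\|u\|^2&=\sum_z2\Im z+\rho_u(\R),\\
\cE(e^{-isx}u)&=\sum_z\Big(2\Im z\,(\Re z-s)^2-\frac23(\Im z)^3\Big)+\int(k-s)^2\dd\rho_u(k).
\end{aligned}
\end{equation}
They follow by comparing \eqref{eq:fact} with $\log|A(iy;u)|=-\|u\|^2y^{-1}+\cE(u)y^{-3}+o(y^{-3})$ as $y\to\infty$.

The next lemma is also classical; see for example \cite{KT2}.

\begin{lemma}[Darboux transformation]\label{lem:darboux}
Let $z=\xi+i\eta$ be an eigenvalue of $u\in L^2$, with norming constant $c$. Let $P(x)$ be the orthogonal projection of $\C^2$ onto $Y_1(x;z)$, and put $\tilde u=u-2\eta P_{21}$. Then
$$
\|\tilde u\|^2=\|u\|^2-2\eta,\qquad A(\lambda;\tilde u)=\frac{\lambda-\overline z}{\lambda-z}A(\lambda;u),
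$$
and the other norming constants are unchanged. The transformation preserves $H^1$ and commutes with the NLS flow. Conversely, if $A(z;\tilde u)\ne0$, then $(\tilde u,z,c)$ determines a unique $u$, and $P$ is the projection orthogonal to $(\tilde Y_1-c\tilde Y_2)(z)$.
\end{lemma}

\begin{proof}
The matrix $D(\lambda)=\lambda-\overline z-2i\eta P$ intertwines the systems \eqref{eq:ZS} and \eqref{eq:lax} for $u$ with those for $\tilde u$. Since $P_{22}$ goes from $0$ at $-\infty$ to $1$ at $+\infty$, the new Jost solutions are $\tilde Y_i=DY_i/(\lambda-z)$. A direct computation gives $|u|^2-|\tilde u|^2=2\eta P_{22}'$. Commutation with the flow extends from Schwartz data to $H^1$ by approximation and Hurwitz's theorem. Finally, $P\tilde Y_i(z)=Y_i(z)$, so $P(\tilde Y_1-c\tilde Y_2)(z)=0$. The converse is the same computation read backwards.
\end{proof}

In particular, a function with distinct eigenvalues $\lambda_1,\dots,\lambda_J$ has mass at least $\sum2\Im\lambda_j$, with equality only for multi-solitons.

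\begin{lemma}[Weak limits]\label{lem:weak}
Assume that $u_n\wto v$ in $L^2$ and $A(\cdot\,;u_n)\to A_\infty$ locally uniformly. Along a subsequence there are analytic functions $A^\pm$, bounded by one, such that
$$
L(u_n)\to A^-L(v),\qquad R(u_n)\to A^+R(v),\qquad A_\infty=A^-A(\cdot\,;v)A^+ .
$$
Let $z$ be a simple zero of $A_\infty$, and let $c_n$ be the norming constant of the eigenvalue of $u_n$ near $z$. Then $z$ is an eigenvalue of $v$ if and only if $c_n$ stays away from $0$ and $\infty$. In this case its norming constant is $\lim c_n\,A^+(z)/A^-(z)$.
\end{lemma}

\begin{proof}
The functions $L(u_n)$ and $R(u_n)$ are bounded by one, bounded in $H^1_{\rm loc}$ in $x$, and analytic in $\lambda$. Hence they converge locally uniformly along a subsequence. The limits are bounded solutions for the potential $v$, so they are multiples of $L(v)$ and $R(v)$. Exactly one of the three factors of $A_\infty$ vanishes at $z$. Now pass to the limit in $L(0;u_n)=c_nR(0;u_n)$. If $A^-(z)=0$ then $c_n\to0$, and if $A^+(z)=0$ then $c_n\to\infty$. In the remaining case we obtain the stated formula.
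\end{proof}

To compute $A^\pm$ we use the following observation. Let $f$ and $\tilde f$ be supported in $x<-\ell$ and $x>\ell$ respectively. For the potential $f+\tilde f$ we have, at $x=0$,
\begin{equation}\label{eq:gap}
L=\big(A(\lambda;f),O(e^{-\ell\Im\lambda})\big),\qquad R=\big(O(e^{-\ell\Im\lambda}),A(\lambda;\tilde f)\big).
\end{equation}
Suppose that, up to $o(1)$ in $L^2$, $u_n$ consists of finitely many pieces separated by gaps whose lengths tend to infinity, and that one piece converges to $v$. Then $A(\cdot\,;u_n)$ is asymptotically the product of the functions $A$ of the pieces. Moreover, $A^-$ and $A^+$ are the limits of the products over the pieces to the left and to the right of $v$.

When $A(\cdot\,;u)$ has exactly one zero near $z_j$, we denote its norming constant by $c_j(u)$. In the next two lemmas we are given points $y_j^n\in\R$ and we assume that
\begin{equation}\label{eq:Cj}
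c_j(T_{y_j^n}u_n)\to C_j\in\C\setminus\{0\},\qquad j=1,\dots,J.
\end{equation}
Along a subsequence, all differences $y_j^n-y_l^n$ converge in $[-\infty,\infty]$. We put $j$ and $l$ in the same \emph{group} if the limit is finite. For each group $g$ we let $y_g^n$ be one of its points $y_j^n$.

\begin{lemma}[Multi-solitons]\label{lem:multi}
Assume \eqref{eq:Cj}, $\limsup\|u_n\|^2\le\sum2\eta_j$, and $A(\lambda;u_n)\to\prod_j\frac{\lambda-z_j}{\lambda-\overline{z_j}}$. Then
$$
\Big\|u_n-\sum_gv_g(\cdot-y_g^n)\Big\|\to0 .
$$
Here $v_g$ is the multi-soliton with eigenvalues $z_j$, $j\in g$, and norming constants
$$
\lim_nc_j(T_{y_g^n}u_n)\,B_g^+(z_j)/B_g^-(z_j),
$$
where $B_g^+$ and $B_g^-$ are the Blaschke products of the groups to the right and to the left of $g$. In particular, two such sequences with the same $y_j^n$ and $C_j$ are asymptotically equal in $L^2$.
\end{lemma}

\begin{proof}
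Let $v_g$ be a weak limit of $T_{y_g^n}u_n$. By Lemma \ref{lem:weak}, its eigenvalues are the $z_j$ with $j\in g$. Therefore
$$
\sum_j2\eta_j\le\sum_g\|v_g\|^2\le\limsup\|u_n\|^2\le\sum_j2\eta_j .
$$
Thus each $v_g$ is a multi-soliton, and the remainder tends to zero in $L^2$. By \eqref{eq:gap} we have $A^\pm=B_g^\pm$.
\end{proof}

In the presence of radiation, the role of the mass is played by the energy in an expanding frame. Put $e_*=-\frac23\sum_j\eta_j^3$.

\begin{lemma}[Solitons and radiation]\label{lem:rad}
Assume \eqref{eq:Cj}, $\|u_n\|\le1$ and $A(\cdot\,;u_n)\to A_\varphi$. Let $t_n\to\infty$ and $y_j^n/2t_n\to\xi_j$. Assume that $w_n=e^{-ix^2/4t_n}u_n\in H^1$ and that
$$
\lim_{M\to\infty}\limsup_n\int_{|x|>Mt_n}|u_n|^2=0.
$$
Then $\liminf\cE(w_n)\ge e_*$. If $\cE(w_n)\to e_*$, then
$$
\|u_n-S_n\|_{L^\infty}\to0
$$
for any multi-solitons $S_n$ whose eigenvalues tend to the $z_j$ and which satisfy $c_j(T_{y_j^n}S_n)\to\kappa_jC_j$.
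\end{lemma}

\begin{proof}
\emph{Step 1.} We may assume that $\cE(w_n)$ is bounded, so that $w_n$ is bounded in $H^1$. We use the profile decomposition \cite{HK}:
$$
w_n=\sum_{l\le m}W_l(\cdot-x_l^n)+\varrho_n^m .
$$
Here $|x_l^n-x_{l'}^n|\to\infty$ for $l\neq l'$, $T_{x_l^n}w_n\wto W_l$, the kinetic energy decouples, and $\lim_m\limsup_n\|\varrho_n^m\|_{L^4}=0$. Consequently,
\begin{equation}\label{eq:dec}
\liminf_n\cE(w_n)\ge\sum_l\cE(W_l)+\limsup_m\liminf_n\|(\varrho_n^m)'\|^2 .
\end{equation}
If $W_l\ne0$, then $x_l^n/2t_n$ is bounded, and we may assume that it tends to $s_l$. Then $T_{x_l^n}u_n\wto v_l$, where $v_l$ equals $e^{is_lx}W_l$ up to a phase.

By Lemma \ref{lem:weak}, the eigenvalues of $v_l$ are those $z_j$ for which $x_l^n-y_j^n$ is bounded. For these $j$ we have $\xi_j=s_l$. So \eqref{eq:trace} gives
$$
\cE(W_l)=-\frac23\sum_{j:\ A(z_j;v_l)=0}\eta_j^3+\int(k-s_l)^2\dd\rho_{v_l}(k).
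$$
Each $z_j$ occurs for at most one $l$. This proves the lower bound.

\emph{Step 2.} Now let $\cE(w_n)\to e_*$. Then each $\rho_{v_l}$ is concentrated at the point $s_l$. Since $A_\varphi/A(\cdot\,;v_l)=A^-A^+$ is bounded by one, we have $\rho_{v_l}\le\rho$. But $\rho$ has no atoms, so $\rho_{v_l}=0$.

By \eqref{eq:trace}, the nonzero profiles are therefore multi-solitons $v_g$, one for each group, and we may take $x_l^n=y_g^n$. The last term in \eqref{eq:dec} vanishes. Hence, up to $o(1)$ in $L^2\cap L^\infty$,
$$
u_n=\sum_gv_g(\cdot-y_g^n)+r_n,\qquad \|(p-x/2t_n)r_n\|\to0,\quad \|r_n\|_{L^\infty}\to0 .
$$

\emph{Step 3.} We determine the norming constants of $v_g$. Let $\ell_n\to\infty$ slowly. Restrict $v_g$ to $|x|\le\ell_n$, and remove from $r_n$ the regions $|x-y_g^n|\le2\ell_n$ by cut-offs with gradient $O(1/\ell_n)$. This changes $u_n$ by $o(1)$ in $L^2$. It splits $r_n$ into pieces lying between consecutive groups, before the first group, and after the last one.

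For such a piece $r$, the ratio $m=\beta_1/\alpha_1$ solves $m'=i\lambda m+r+\overline rm^2$. By contraction, $\|m\|_{L^\infty}\le C\|r\|_{L^\infty}$. Therefore
$$
\log A(\lambda;r)=-\int\overline rm=-i\int\frac{|\hat r(k)|^2}{\lambda-k}\dd k+o(1).
$$
Moreover,
$$
\|(e^{isp}-e^{isx/2t_n})r\|\le|s|\,\|(p-x/2t_n)r\|+Cs^2/t_n\to0.
$$
Hence $\|(f(p)-f(x/2t_n))r\|\to0$ for all $f\in C_c^\infty$. So any vague limit of $|\hat r|^2\dd k$ is supported in the closed interval between the values $\xi$ of the two adjacent groups, or in the corresponding half-line.

By \eqref{eq:gap} and \eqref{eq:fact}, these limits add up to $\rho$. Since $\rho$ has no atoms, the pieces to the left of $g$ contribute exactly the restriction of $\rho$ to $k<\xi_j$, where $j\in g$. For the weak limit $v_g$ this gives
$$
\frac{A^+(z_j)}{A^-(z_j)}=\kappa_j\,\frac{B_g^+(z_j)}{B_g^-(z_j)} .
$$
Lemmas \ref{lem:weak} and \ref{lem:multi} now show that $S_n-\sum_gv_g(\cdot-y_g^n)\to0$ in $L^2$. By \eqref{eq:trace}, $S_n$ is bounded in $H^1$, so the convergence also holds in $L^\infty$.
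\end{proof}

\section{Quantized scattering data}\label{sec:Wick}

We work in the Fock space over $L^2(\R)$, with number operator $\cN$ and Hamiltonian
$$
H=\int\partial_xa_x^*\,\partial_xa_x\dd x-\hbar\int a_x^*a_x^*a_xa_x\dd x .
$$
On $\gH^N$ it coincides with $H_N$. All operator bounds are understood on the sectors $\cN\le2N$. There the norm
$$
\|\Psi\|_+^2=\langle\Psi,(1+\hbar\,{\rm d}\Gamma(p^2))\Psi\rangle
$$
is equivalent to $\langle\Psi,(C+\hbar H)\Psi\rangle$, so it stays bounded under the evolution. We write $O_+(\hbar)$ for a quadratic form bounded by $C\hbar\|\Psi\|_+\|\Psi'\|_+$.

We also need the following consequence of the embedding $H^1\subset C^{1/2}$. If $\int w=1$, $\int(1+|x|)|w|<\infty$ and $w_\eps=\eps^{-1}w(\cdot/\eps)$, then
\begin{equation}\label{eq:delta}
|\langle f,(\delta-w_\eps)(x_1-x_2)g\rangle|\le C\eps^{1/2}\|(1+|p_1|)f\|\,\|(1+|p_1|)g\| .
\end{equation}

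Let $\cA$ be the algebra of functionals
$$
F(u)=\sum_{m,n}\langle u^{\otimes m},K_{mn}u^{\otimes n}\rangle,\qquad K_{mn}:\gH^n\to\gH^m,
$$
with $|m-n|$ bounded and $\sum r^{m+n}\|K_{mn}\|<\infty$ for all $r$. Let $\cA_1$ be the subalgebra for which $\partial_{x_1}K_{mn}$ and $\partial_{x_1}K_{mn}^*$ satisfy the same summability condition. Our estimates depend only on these sums, which are invariant under translations.

The Wick quantization $\Op(F)$ is obtained by replacing $u(x)$ with $\sqrt\hbar\,a_x$ and normal ordering. We write $\dot F$ for the derivative of $F$ along the NLS flow.

\begin{lemma}\label{lem:wick}
\begin{itemize}
\item[(i)] For $F,G\in\cA$, the operator $\Op(F)$ is bounded uniformly in $N$, and
$$
\Op(F)\Op(G)=\Op(FG)+O(\hbar),\qquad[\Op(F),\Op(G)]=\hbar\Op(\{F,G\})+O(\hbar^2).
$$
\item[(ii)] For $F\in\cA_1$, $\Op(F)$ is uniformly bounded with respect to $\|\cdot\|_+$. So is $\Op(F)^{-1}$, if $\Op(F)$ commutes with $\cN$ and $\Op(F)\ge c>0$.
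\item[(iii)] For $F\in\cA_1$ we have $i[H,\Op(F)]=\Op(\dot F)+O_+(\hbar)$ as quadratic forms. The error vanishes if all functions in the ranges of $K_{mn}$ and $K_{mn}^*$ vanish on $\{x_1=x_2\}$.
\end{itemize}
\end{lemma}

\begin{proof}
The quantization of the $(m,n)$ term has norm at most $C^{m+n}\|K_{mn}\|$. Wick's theorem (see \cite{AN}) gives
$$
\Op(F)\Op(G)=\sum_k\frac{\hbar^k}{k!}\Op(\partial_u^kF\cdot\partial_{\bar u}^kG).
$$
For two kernels $K_{mn}$ and $K'_{m'n'}$, the $k$-th kernel on the right has norm at most $\hbar^kk!\binom nk\binom{m'}k\|K_{mn}\|\|K'_{m'n'}\|$. Only $k\le3N$ contributes, and then $\hbar^kk!\le\hbar^2k^23^k$ for $k\ge2$. This proves (i).

For (ii), note that $[\partial_xa_x,\Op(F)]=\sqrt\hbar\Op(\partial_x\partial_{\bar u(x)}F)$. This is $O(\sqrt\hbar)$ as a map into Fock space valued $L^2$ functions of $x$. For the inverse, use $[\partial_xa_x,X^{-1}]=-X^{-1}[\partial_xa_x,X]X^{-1}$.

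For (iii), we apply Wick's theorem to $\hbar H=\Op(\cE)$. There are at most two contractions, and we find
$$
i[H,\Op(F)]=\Op(\dot F)-i\hbar\Op\Big(\int\overline{u(x)}^2\partial^2_{\bar u(x)}F-u(x)^2\partial^2_{u(x)}F\dd x\Big).
$$
The last term has the kernels $m(m-1)\delta(x_1-x_2)K_{mn}$ and $n(n-1)K_{mn}\delta(x_1-x_2)$. Since $K_{mn}$ and $K_{mn}^*$ map into $H^1$, the trace inequality bounds this term by $O_+(\hbar)$. It vanishes under the stated condition.
\end{proof}

If $\dot F$ agrees with some $G\in\cA$ on Schwartz functions, then the form $\Op(\dot F)$ is given by the bounded operator $\Op(G)$. This follows by polarization and density.

\begin{lemma}\label{lem:jost}
The following holds uniformly for $\lambda$ in compact subsets of $\C_+$ and $x,x'$ in compact subsets of $\R$. Let $\omega\in C_c^\infty(\R)$.
\begin{itemize}
\item[(i)] The components of $Y_1(x)$, $Y_2(x)$, their $\lambda$-derivatives, and the entries of the transfer matrix of \eqref{eq:ZS} from $x'$ to $x$ belong to $\cA$. If $F_x$ is bounded in $\cA$, then $\int\omega(x)u(x)F_x\dd x\in\cA$.
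\item[(ii)] The functionals $\int\omega\langle Y_a,Y_b\rangle\dd x$, $a,b\in\{1,2\}$, belong to $\cA_1$. So do $A(\lambda)$ and its $\lambda$-derivatives.
\item[(iii)] $\Op(A(\lambda))$ and its $\lambda$-derivatives commute with $H$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:series}, every homogeneous term of $L(x)$, $R(x)$ or $A$ is an integral over an ordered chain of variables which carry $u$ and $\overline u$ alternately. Its weight consists of factors $e^{i\lambda|x_i-y_i|}$, each linking a $u$ to a neighbouring $\overline u$, and of at most one factor linking the end of the chain to $x$.

The kernel is thus dominated by a tensor product of convolutions with $e^{-|\cdot|\Im\lambda}$ and at most one $L^2$ function. The $n$ variables carrying $u$ are ordered, and restricting a symmetric function to an ordered sector divides its norm by $\sqrt{n!}$. Hence $\|K_{mn}\|\le C^{n+1}/\sqrt{n!}$.

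The same bound holds for the transfer matrix, whose chains lie in a bounded interval. The $\lambda$-derivatives are handled by Cauchy's formula. The last claim in (i) follows from the Cauchy--Schwarz inequality.

Differentiating a kernel in one variable either produces a factor $\pm i\lambda$, or sets this variable equal to one of its neighbours in the chain. A neighbour is either a variable of the opposite type or the point $x$. In the first case we obtain the identity operator in one variable, while one link disappears or two links merge. In the second case we obtain a delta function at $x$, which becomes the $L^2$ function $\omega$ after integration in $x$. In both cases the above bound remains true. This proves (ii).

In the kernel of $A$, any two variables of the same type are separated by an integration variable of the other type. So the condition in Lemma \ref{lem:wick}(iii) is satisfied. Since $\dot A=0$, we obtain (iii).
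\end{proof}

\section{Fluctuations of the eigenvalues}\label{sec:fluct}

From now on the sequence $t_N=o(N)$ is fixed. Consider unit vectors $\Xi_N\in\gH^N$ and points $\lambda^N=(\lambda_1,\dots,\lambda_J)\in\C_+^J$. Put
$$
d_j(u)=A'(\lambda_j;u)-A'_\varphi(\lambda_j).
$$
We call the sequence $(\Xi_N,\lambda^N)$ \emph{sharp} if $\lambda_j\to z_j$, $\gamma^{(1)}_{\Xi_N}\to\proj\varphi$, $\|\Xi_N\|_+$ is bounded, and
\begin{equation}\label{eq:sharp}
(1+t_N)\Big(\|\Op(A(\lambda_j))\Xi_N\|+\|\Op(d_j)\Xi_N\|^2\Big)\to0\qquad\text{for all }j.
\end{equation}
We write $\Xi_N(t)=e^{-itH}\Xi_N$. The main result of this section is

\begin{lemma}[Decomposition]\label{lem:dec}
There is a random sequence $(\Xi_N,\lambda^N)$, sharp in probability, with the following properties. The vector $\zeta^N=\sqrt N(\lambda^N-z)$ converges in law to $\zeta$. Moreover, $\E\|\Xi_N\|_+^2\le C$, and for all $k$,
\begin{equation}\label{eq:mix}
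\sup_{t\in\R}\Tr\big|\E\gamma^{(k)}_{\Xi_N(t)}-\gamma^{(k)}_{\Psi_N(t)}\big|\to0 .
\end{equation}
\end{lemma}

We need a central limit theorem at time zero, of the kind proved in \cite{BKS}.

\begin{lemma}\label{lem:clt}
Let $F\in\cA$ be real and invariant under phase rotations, and put $h=Q\,\partial_{\bar u}F(\varphi)$. In the state $\Psi_N(0)$, the observable $\sqrt N(\Op(F)-F(\varphi))$ has a bounded second moment. Its law converges to that of $a^*(h)+a(h)$ in the state $\Phi$.
\end{lemma}

\begin{proof}
Let $\mathcal U_N$ be the unitary map $\sum_n\varphi^{\otimes(N-n)}\otimes_s\psi_n\mapsto(\psi_n)_{n\le N}$ of \cite{LNSS}. In effect, it replaces $a(\varphi)$ by $\sqrt{N-\cN}$. Insert $1=\proj\varphi+Q$ in every variable of every kernel of $F$.

The terms without $Q$ give $F(\varphi)$, and the terms with one $Q$ give $N^{-1/2}(a^*(h)+a(h))$, both up to $O((\cN+1)/N)$. All other terms are $O((\cN+1)/N)$. Thus, for $\Phi'$ with at most $N$ particles,
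$$
\big\|\big(\sqrt N\,\mathcal U_N(\Op(F)-F(\varphi))\mathcal U_N^*-a^*(h)-a(h)\big)\Phi'\big\|\le CN^{-1/2}\|(\cN+1)\Phi'\| .
$$
Since $\cN\le N$ and $\langle\Phi,\cN\Phi\rangle<\infty$, the second moment is bounded. We also have convergence on vectors with finitely many particles, which form a core for $a^*(h)+a(h)$. This implies strong resolvent convergence, and hence convergence in law.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dec}]
\emph{Step 1: Construction.} Put $b_j(u)=-A(z_j;u)/A'_\varphi(z_j)$. This is the linearized displacement of the $j$-th eigenvalue. Let $B_1,\dots,B_{2J}$ be the quantizations of the real and imaginary parts of $b_1,\dots,b_J$, acting on $\gH^N$. They are self-adjoint and commute with $H$.

Put $d_j^0=A'(z_j;\cdot)-A'_\varphi(z_j)$. By \eqref{eq:poisson} and Lemma \ref{lem:wick},
\begin{equation}\label{eq:comm}
[B_a,B_b]=O(\hbar^2),\qquad[B_a,\Op(d_j^0)]=O(\hbar^2),\qquad [B_a,\Op(F)]=O(\hbar)\quad(F\in\cA).
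\end{equation}
The operators associated with $b_j$ by Lemma \ref{lem:clt} are the $\zeta_j$ in \eqref{eq:zeta}. Their real and imaginary parts commute. This follows from \eqref{eq:poisson} and from the fact that $\langle\varphi,\partial_{\bar u}F(\varphi)\rangle$ is real for real phase-invariant $F$.

Since $t_N=o(N)$, we can choose $\eps=\eps_N$ such that
$$
N\eps\to\infty,\qquad (\sqrt N+t_N)\,\eps\to0 .
$$
Let $g(s)=(2\pi\eps^2)^{-1/4}e^{-s^2/4\eps^2}$. For $y\in\R^{2J}\simeq\C^J$ define
$$
M_y=g(B_1-y_1)\cdots g(B_{2J}-y_{2J}).
$$
Then $\int M_y^*M_y\dd y=1$, and $M_y$ commutes with $H$. Abbreviate $\Psi=\Psi_N(0)$. Let $y$ be random with density $\|M_y\Psi\|^2$, and put
$$
\Xi_N=\frac{M_y\Psi}{\|M_y\Psi\|},\qquad\lambda^N=z+y .
$$

The Fourier transform of $M_y$ in $y$ is $\prod_a\hat g(s_a)\,V_s$, where $V_s=e^{is_1B_1}\cdots e^{is_{2J}B_{2J}}$. By Plancherel's theorem, for every bounded $X$,
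\begin{equation}\label{eq:planch}
\E\langle\Xi_N(t),X\Xi_N(t)\rangle=\int\prod_a|\hat g(s_a)|^2\,\langle V_s\Psi_N(t),XV_s\Psi_N(t)\rangle\dd s .
\end{equation}
Here $s$ is distributed as a Gaussian vector of size $1/\eps$.

\emph{Step 2: Density matrices.} Take $X=\Op(F)$ with $F(u)=\langle u^{\otimes k},Ku^{\otimes k}\rangle$ and $\|K\|\le1$. By \eqref{eq:comm}, $\|[V_s,X]\|\le C_k|s|\hbar$. So the supremum in \eqref{eq:mix} is $O(\hbar/\eps)=o(1)$.

In particular, $\gamma^{(1)}_{\Xi_N}\to\proj\varphi$ in probability. Moreover, $\E\langle\Xi_N,H\Xi_N\rangle=\langle\Psi,H\Psi\rangle\le CN$.

\emph{Step 3: Law of $y$.} Multiplication by $y_a$ acts as $-i\partial_{s_a}$ on the Fourier side. We have $\|\hat g'\|=\eps$ and $-i\partial_{s_a}V_s=B_aV_s+O(|s|\hbar^2)$. Therefore
\begin{equation}\label{eq:pointer}
\E\|(B_a-y_a)\Xi_N\|^2\le C\eps^2+C\hbar^4\eps^{-2}\le C\eps^2 .
\end{equation}
For fixed $\sigma\in\R^{2J}$, it follows from \eqref{eq:pointer}, \eqref{eq:planch} and \eqref{eq:comm} that
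$$
\E\,e^{i\sqrt N\sigma\cdot y}=\langle\Psi,e^{i\sqrt N\sigma\cdot B}\Psi\rangle+O(\sqrt N\eps)+O(\sqrt N\hbar^2/\eps).
$$
By Lemma \ref{lem:clt}, $\sqrt Ny$ converges in law to $\zeta$.

\emph{Step 4: Sharpness.} By \eqref{eq:planch}, \eqref{eq:comm} and Lemma \ref{lem:clt},
$$
\E\|\Op(d_j^0)\Xi_N\|^2\le C\hbar+C\hbar^4\eps^{-2}\le C\hbar.
$$
Now regard $y_j$ as a complex number. Taylor's formula in $\cA$ gives
$$
A(\lambda_j)=A'_\varphi(z_j)(y_j-b_j)+y_jd_j^0+O(|y_j|^2),\qquad d_j=d_j^0+O(|y_j|).
$$
Recall that $\sqrt Ny$ is tight. With \eqref{eq:pointer}, we find that the large bracket in \eqref{eq:sharp} is $O(\eps+\hbar)$ in probability. This completes the proof.
\end{proof}

\section{Soliton dynamics}\label{sec:motion}

Consider a sequence of $N$-body states, possibly mixed. A \emph{classical field} for it is a sequence of random functions $U_N$, with $\|U_N\|\le1$ and with phase-invariant law, such that
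$$
\Tr\big|\gamma_N^{(k)}-\E\proj{U_N^{\otimes k}}\big|\to0\qquad\text{for all }k.
$$
In this case $\langle\Op(F)\rangle-\E F(U_N)\to0$ for $F\in\cA$, uniformly over translates of $F$.

\begin{lemma}\label{lem:field}
\begin{itemize}
\item[(i)] If $(\Xi_N,\lambda^N)$ is sharp, then $\Xi_N(s)$ has a classical field, with errors uniform in $0\le s\le t_N$. Its law depends linearly on the state.
\item[(ii)] Let $q=p-\nu_Nx$ with $\nu_N\in\R$. Consider states with $\Tr q^2\gamma_N^{(1)}\le C$ and a classical field $U_N$. After a change of $U_N$ which tends to zero in $L^2$ in probability, we have
$$
\E\|qU_N\|^2\le\Tr q^2\gamma_N^{(1)}+o(1),\qquad\E\int|U_N|^4=\Tr\delta(x_1-x_2)\gamma_N^{(2)}+o(1).
$$
\end{itemize}
\end{lemma}

\begin{proof}
We use the localized quantitative de Finetti theorem \cite{CKMR,LNR}. For a projection $P$ of rank $n$ on $L^2(\R)$, it associates linearly with each bosonic $N$-body state a phase-invariant probability measure $\mu$ on the unit ball of $PL^2$, such that
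$$
\Tr\Big|P^{\otimes k}\gamma^{(k)}P^{\otimes k}-\int\proj{u^{\otimes k}}\dd\mu(u)\Big|\le\frac{C_kn}N .
$$
Choose $\ell\gg1+t_N$ and $\Lambda\to\infty$ with $\ell\Lambda=o(N)$. Let $P$ project onto the Neumann modes of $[-\ell,\ell]$ with frequency at most $\Lambda$. Its rank is $o(N)$.

The kinetic energy per particle is bounded. Hence the expectation of $f(x_1/\ell)$, for a smooth cut-off $f$, changes at the rate $O(1/\ell)$. So the mass outside $[-\ell,\ell]$ is $o(1)$ up to time $t_N$, and $\Tr(1-P)\gamma^{(1)}\le o(1)+C\Lambda^{-2}$. This proves (i).

For (ii), let $M_N\to\infty$ so slowly that the expectations of $\min(q^2,M_N)$ in $\gamma_N^{(1)}$ and in $U_N$ differ by $o(1)$. Replace $U_N$ by $\mathbf 1(q^2\le M_N)U_N$. This gives the first bound. The second follows from \eqref{eq:delta}, which also holds with $q$ in place of $p$.
\end{proof}

The next lemma is the central step of the proof.

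\begin{lemma}[Motion of the solitons]\label{lem:motion}
Let $(\Xi_N,\lambda^N)$ be sharp, let $0\le s_N\le t_N$, and let $U_N$ be a classical field for $\Xi_N(s_N)$. Put $y_j=2s_N\Re\lambda_j$. Then $A(\cdot\,;U_N)\to A_\varphi$ locally uniformly in probability, and
$$
\Big(e^{-i|\lambda_j|^2s_N}c_j(T_{y_j}U_N)\Big)_{j}\ \longrightarrow\ (e^{i\theta}c_j)_j
$$
in law, where $\theta$ is uniformly distributed on $[0,2\pi)$.
\end{lemma}

\begin{proof}
For fixed $\lambda$ we have
$$
\E|A(\lambda;U_N)-A_\varphi(\lambda)|^2=\|(\Op(A(\lambda))-A_\varphi(\lambda))\Xi_N(s_N)\|^2+o(1).
$$
The norm on the right is conserved, and it is $o(1)$ at time zero. With Vitali's theorem this proves the first claim.

\emph{Step 1: The observables.} Fix $j$ and write $\lambda=\lambda_j=\xi+i\eta$, $A=A(\lambda)$ and $d=d_j$. Let $Y_1,Y_2$ be the Jost solutions of $T_{2\xi t}u$ at $\lambda$. Put $Z_1=e^{-i|\lambda|^2t}Y_1$ and $Z_2=Y_2$. Fix $0\le\omega\in C_c^\infty(\R)$ with $\int\omega=1$, and define
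$$
\Gamma_{ab}=\int\omega\langle Z_a,Z_b\rangle\dd x,\qquad W=\Gamma_{11}+\Gamma_{22}+|d|^2,\qquad G_{ab}=\frac{\Gamma_{ab}}W .
$$
By Lemma \ref{lem:jost}, $\Gamma_{ab}$ and $W$ are bounded in $\cA_1$, uniformly in $t$.

Differentiating $A=\det(Y_1,Y_2)$ in $\lambda$ gives, at every $x$,
$$
A'_\varphi(\lambda)=\det(\partial_\lambda Y_1,Y_2)+\det(Y_1,\partial_\lambda Y_2)-d .
$$
The left side is a number which stays away from zero, because $z_j$ is a simple zero. Hence $W\ge c>0$ on the unit ball of $L^2$. Quantizing the same identity with Lemma \ref{lem:wick}(i), we get for every $\Psi$ and large $N$
$$
\|\Psi\|\le C\sum_{a,i}\|\Op(Z_a^i(x))\Psi\|+C\|\Op(d)\Psi\| ,
$$
where $Z^i_a$ are the components of $Z_a$. We square this and integrate against $\omega$. Since $\Op(F)^*\Op(F)=\Op(|F|^2)+O(\hbar)$, we find that $\Op(W)\ge c>0$ as well.

We can therefore define
$$
\widehat G_{ab}(t)=\Op(W)^{-1}\Op(\Gamma_{ab}).
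$$
These operators and their adjoints are bounded for both $\|\cdot\|$ and $\|\cdot\|_+$. The algebra generated by $\Op(\cA)$ and $\Op(W)^{-1}$ is commutative up to $O(\hbar)$. So every algebraic identity between elements of $\cA$ and $1/W$ holds for the corresponding operators up to $O(\hbar)$.

\emph{Step 2: The classical derivative.} Let $D$ be the total time derivative along the NLS flow, including the explicit dependence on $t$. Since $\lambda^2-2\xi\lambda=-|\lambda|^2$, it follows from \eqref{eq:ZS} and \eqref{eq:lax} that $Z_1$ and $Z_2$ solve the same equation
$$
DZ_a=\widetilde\sB Z_a,\qquad\widetilde\sB=\sB+2\xi\Big(-\frac{i\lambda}2\sigma_3+\sM\Big)-\frac i2|\lambda|^2 .
$$
The terms containing $u'$ and $|u|^2$ are anti-Hermitian, and $\widetilde\sB+\widetilde\sB^*=-2i\eta\sM$. Thus
$$
D\Gamma_{ab}=M_{ab}:=-2i\eta\int\omega\langle Z_a,\sM Z_b\rangle\dd x .
$$
By Lemma \ref{lem:jost}(i), $M_{ab}$ is bounded in $\cA$. Since $Dd=0$,
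\begin{equation}\label{eq:DG}
W^2DG_{ab}=\sum_{e=1}^2\big(M_{ab}\Gamma_{ee}-\Gamma_{ab}M_{ee}\big)+M_{ab}|d|^2 .
\end{equation}

Let $\mathsf T(x,x')$ be the transfer matrix. Then
$$
Y_1(x)Y_2(x')^{\rm T}-Y_2(x)Y_1(x')^{\rm T}=A\;\mathsf T(x,x')\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
$$
In other words, $Z_1\otimes Z_2-Z_2\otimes Z_1$ is $A$ times a kernel with values in $\cA$. On the other hand, with scalar products taken with the weight $\omega(x)\omega(x')$,
$$
M_{ab}\Gamma_{ee}-\Gamma_{ab}M_{ee}=-2i\eta\Big(\langle Z_a\otimes Z_e,(\sM\otimes1)Z_b\otimes Z_e\rangle-\langle Z_e\otimes Z_a,(\sM\otimes1)Z_e\otimes Z_b\rangle\Big).
$$
We exchange the two factors on each side of the first scalar product. Then \eqref{eq:DG} becomes
\begin{equation}\label{eq:ideal}
W^2DG_{ab}=F_1A+F_2\overline A+F_3|d|^2,
\end{equation}
with $F_1,F_2,F_3$ bounded in $\cA$.

\emph{Step 3: The quantum derivative.} Let $\mathcal D=\partial_t+i[H,\cdot\,]$. By Lemma \ref{lem:wick}(iii),
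$$
\mathcal D\Op(\Gamma_{ab})=\Op(M_{ab})+O_+(\hbar),\qquad\mathcal D\Op(W)=\Op(M_{11}+M_{22})+O_+(\hbar).
$$
Let $X(t)$ be a fixed product of operators $\widehat G_{ab}(t)$ and their adjoints, with arbitrary values of $j$. We apply the Leibniz rule and the identity $\mathcal D(Y^{-1})=-Y^{-1}(\mathcal DY)Y^{-1}$. By Lemma \ref{lem:wick}(ii), the errors remain $O_+(\hbar)$.

The remaining terms are products of bounded operators, which we may reorder at the cost $O(\hbar)$. So \eqref{eq:ideal} gives
$$
\mathcal DX=\sum_j\Big(X_j\Op(A(\lambda_j))+\Op(A(\lambda_j))^*X_j'+\Op(d_j)^*X_j''\Op(d_j)\Big)+O_+(\hbar),
$$
where $X_j,X_j',X_j''$ are uniformly bounded. Since $\Op(A(\lambda_j))$ and $\Op(d_j)$ commute with $H$,
$$
\Big|\frac{\rm d}{{\rm d}t}\langle\Xi_N(t),X(t)\Xi_N(t)\rangle\Big|\le C\hbar+C\sum_j\Big(\|\Op(A(\lambda_j))\Xi_N\|+\|\Op(d_j)\Xi_N\|^2\Big).
$$
By \eqref{eq:sharp} and $t_N=o(N)$, the expectation of $X$ changes by $o(1)$ between the times $0$ and $s_N$.

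\emph{Step 4: Conclusion.} Both $W$ and $\Op(W)$ take their values in a fixed interval $[c,C]$, on which $1/x$ is a uniform limit of polynomials. So the expectation of $X$ equals, up to $o(1)$, the mean of the corresponding product of the $G_{ab}$ over a classical field. At time zero, $e^{i\theta}\varphi$ is a classical field.

Hence the joint moments of the bounded random matrices $G(s_N,U_N)$, $j=1,\dots,J$, are asymptotically those of $G(0,e^{i\theta}\varphi)$. The same is then true of their joint laws.

Finally, suppose that $A(\cdot\,;u)\to A_\varphi$ with $\|u\|\le1$. Then $d\to0$, and the distance from $\lambda_j$ to the $j$-th eigenvalue of $u$ tends to zero. At this eigenvalue $Z_1=\hat cZ_2$, where $\hat c=e^{-i|\lambda_j|^2t}c_j(T_{2\xi t}u)$. Therefore
$$
G_{11}=\frac{|\hat c|^2}{1+|\hat c|^2}+o(1),\qquad G_{21}=\frac{\hat c}{1+|\hat c|^2}+o(1).
$$
These two numbers determine $\hat c$ continuously on the Riemann sphere. This ends the proof.
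\end{proof}

\section{Proof of Theorem \ref{thm:main} ($\rho=0$)}\label{sec:proof0}

The first part of the argument applies to every $\rho$. Take $(\Xi_N,\lambda^N)$ from Lemma \ref{lem:dec}. Conditionally on it, let $U_N$ be the field that Lemma \ref{lem:field}(i) associates with $\Xi_N(t_N)$. By \eqref{eq:mix}, $U_N$ is a classical field for $\Psi_N(t_N)$.

Put $y_j=2t_N\Re\lambda_j$. By Lemma \ref{lem:motion}, we can multiply $U_N$ by a random phase so that, in probability,
\begin{equation}\label{eq:U}
A(\cdot\,;U_N)\to A_\varphi,\qquad e^{-i|\lambda_j|^2t_N}c_j(T_{y_j}U_N)\to c_j .
\end{equation}
The phase does not change $\proj{U_N^{\otimes k}}$. On the other hand, $-\lambda^2+2\lambda\Re\lambda=|\lambda|^2$, so the multi-soliton in Theorem \ref{thm:main} satisfies
\begin{equation}\label{eq:S}
e^{-i|\lambda_j|^2t_N}c_j(T_{y_j}S_N)=\kappa_jc_j .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main} for $\rho=0$]
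Here $\kappa_j=1$ and $\sum2\eta_j=1\ge\|U_N\|^2$. Along subsequences the factors $e^{i|\lambda_j|^2t_N}$ converge, so \eqref{eq:U} and \eqref{eq:S} allow us to apply Lemma \ref{lem:multi}. It gives $\|U_N-S_N\|\to0$ in probability. This implies \eqref{eq:main} with $r_N=0$.
\end{proof}

We now deduce the corollary from Theorem \ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor}]
Let us first show that $\Re\zeta$ has a density. We have $\Re\zeta_j=a^*(h_j)+a(h_j)$, where $h_j$ differs from $\partial_{\bar u}\Re z_j(\varphi)$ by a real multiple of $\varphi$.

Using Lemma \ref{lem:darboux}, remove $z_l$ from $\varphi$ and put it back at $z_l+s$, $s\in\R$, with the same norming constant. This gives a differentiable curve through $\varphi$ in the unit sphere of $L^2$, along which only the $l$-th eigenvalue moves. Its tangent vector $v_l$ satisfies $2\Re\langle h_j,v_l\rangle=\delta_{jl}$. Thus the $h_j$ are linearly independent over $\R$.

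Their scalar products are real, since the $\Re\zeta_j$ commute. So $\Re\zeta$ is an invertible linear image of the position operators of $J$ oscillators. It therefore has a density in every state.

By Skorokhod's theorem we may assume that $\zeta^N\to\zeta$ almost surely. If $t_N/\sqrt N\to\tau<\infty$, then
\begin{equation}\label{eq:tau}
c_j(T_{2\xi_jt_N}S_N)=\kappa_jc_je^{i\xi_j^2t_N-i(\lambda_j-\xi_j)^2t_N}=\kappa_jc_je^{i|z_j|^2t_N}\big(e^{2\eta_j\tau\zeta_j}+o(1)\big).
\end{equation}
Now (i) follows from Lemma \ref{lem:multi}.

If $t_N/\sqrt N\to\infty$, then $|y_j-y_l|\to\infty$ in probability for $j\ne l$, because $\Re\zeta$ has a density. All groups are then singletons, and Lemma \ref{lem:multi} gives the decomposition in (iii) with $X_j=y_j+O(1)$.

Moreover, $\sup_x\mathbb P(|X_j-x|\le\ell)\to0$ for every fixed $\ell$. Hence $\E|\langle f,S_N\rangle|^2\to0$ uniformly over unit vectors $f$. Since $\|r_N\|^2\to\rho(\R)$, we obtain the bound on $\|\gamma^{(1)}\|$ in (iii).

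For (ii), note that $\rho(\R)<1$. So it remains to consider $t_N/\sqrt N\to\tau\in(0,\infty)$. Suppose that $\|\gamma^{(1)}_{\Psi_N(t_N)}\|\to1$ along a subsequence. Then, up to a phase, $S_N+r_N$ is asymptotically equal in $L^2$ to a deterministic function.

The weak limit of $T_{2\xi_1t_N}(S_N+r_N)$ would then be deterministic up to a phase. But by \eqref{eq:tau} and Lemma \ref{lem:multi}, this limit is a multi-soliton whose norming constant at $z_1$ has modulus $Ce^{2\eta_1\tau\Re\zeta_1}$ with a deterministic $C>0$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main} ($\rho\ne0$)}\label{sec:proof1}

In this section $t_N\to\infty$. In order to apply Lemma \ref{lem:rad}, we need an upper bound on the energy in the expanding frame. It will come from the following lower bound on the interaction.

\begin{lemma}\label{lem:pot}
If $(\Xi_N,\lambda^N)$ is sharp, then
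$$
\liminf_{N\to\infty}\frac2{t_N^2}\int_0^{t_N}s\,\Tr\delta(x_1-x_2)\gamma^{(2)}_{\Xi_N(s)}\dd s\ge\frac43\sum_j\eta_j^3 .
$$
\end{lemma}

\begin{proof}
\emph{Step 1: Local limits.} Let $s$ be random with density $2s/t_N^2$ on $[0,t_N]$, and let $U_N$ be the classical field of $\Xi_N(s)$. By Lemma \ref{lem:field}(ii) with $q=p$, we may assume that $\E\|U_N'\|^2\le C$ and that the quantity to be estimated is $\E\int|U_N|^4+o(1)$.

Along a subsequence, form the groups associated with the points $2t_N\Re\lambda_j$. Fix a group $g$, put $\xi_N=\Re\lambda_j$ for one $j\in g$, and let
$$
V_N=e^{-i\xi_Nx}T_{2\xi_Ns}U_N .
$$
Along a further subsequence, the law of $V_N$ converges to a probability measure $\mu_g$ on the unit ball of $L^2$, equipped with the weak topology. We have $\int\|v\|_{H^1}^2\dd\mu_g<\infty$.

By Lemmas \ref{lem:motion} and \ref{lem:weak}, $\mu_g$-almost every $v$ has the eigenvalues $i\eta_j$, $j\in g$. The distances between the points $2\xi_Ns$ of different groups tend to infinity in probability. So, by Fatou's lemma, it suffices to prove that
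\begin{equation}\label{eq:goal}
\int\|v\|_{L^4}^4\dd\mu_g(v)\ge\frac43\sum_{j\in g}\eta_j^3 .
\end{equation}

\emph{Step 2: Invariance.} We claim that $\mu_g$ is invariant under the NLS flow. By Galilean invariance, $V_N$ is a classical field for the time average of a solution of the many-body equation with bounded energy per particle.

Let $F$ be a polynomial in finitely many $\langle f,u\rangle$ and their conjugates, with $f\in C_c^\infty$. Integrating by parts in $s$, we see that the averaged expectation of $i[H,\Op(F)]$ is $O(1/t_N)$. By Lemma \ref{lem:wick}(iii), the averaged expectation of $\Op(\dot F)$ tends to zero.

Using \eqref{eq:delta}, we can smear the delta function in $\dot F$, which produces an element of $\cA$. It follows that $\E\dot F(V_N)\to0$. The functional $\dot F$ is weakly continuous on balls of $H^1$, and it is bounded by $C(1+\|u\|_{H^1})$ for $\|u\|\le1$. Hence
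$$
\int\dot F\dd\mu_g=0 .
$$
By polynomial approximation, this extends to all $C^1$ functions of finitely many $\langle f,u\rangle$.

Take a countable set of $f\in C_c^\infty$ which is dense in $H^1$, and use the real and imaginary parts of $\langle f,u\rangle$ as coordinates in $\R^\infty$. Then $\mu_g$ is a stationary solution of the continuity equation for the NLS vector field, and each component of this field is $\mu_g$-integrable.

Under these conditions, the superposition principle \cite[Theorem 7.1]{AT} provides a probability measure on paths $v(t)$, $0\le t\le1$. These paths solve the equation in each coordinate, and $v(t)$ has law $\mu_g$ for every $t$. Almost every path is thus a solution of the NLS in $L^\infty_tL^2\cap L^2_tH^1$.

Such solutions are determined by their initial data, because
$$
\frac{\rm d}{{\rm d}t}\|v_1-v_2\|^2\le C\big(\|v_1\|_{L^\infty}^2+\|v_2\|^2_{L^\infty}\big)\|v_1-v_2\|^2 .
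$$
This proves the claim.

\emph{Step 3: Virial identity.} Let $\mu$ be any invariant probability measure on the unit ball of $L^2$ with $\int\|v\|_{H^1}^2\dd\mu<\infty$. For real $\chi\in C_c^\infty$, solutions of the NLS satisfy
$$
\frac{\rm d}{{\rm d}t}\Im\int\chi\,\overline vv'=\int\chi'\big(2|v'|^2-|v|^4\big)-\frac12\int\chi'''|v|^2 .
$$
By invariance, the right side has mean zero. Take $\chi(x)=\ell\chi_1(x/\ell)$ with $\chi_1(x)=x$ near zero, and let $\ell\to\infty$. We obtain
\begin{equation}\label{eq:vir}
\int\|v\|_{L^4}^4\dd\mu=-2\int\cE(v)\dd\mu .
\end{equation}

Let $\tilde v$ be obtained from $v$ by removing the eigenvalues $i\eta_j$, $j\in g$. By Lemma \ref{lem:darboux}, the image of $\mu_g$ under $v\mapsto\tilde v$ is invariant. By \eqref{eq:trace},
$$
\cE(v)=\cE(\tilde v)-\frac23\sum_{j\in g}\eta_j^3 .
$$
We apply \eqref{eq:vir} to both measures and find that
$$
\int\|v\|_{L^4}^4\dd\mu_g=\int\|\tilde v\|_{L^4}^4\dd\mu_g+\frac43\sum_{j\in g}\eta_j^3 .
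$$
This implies \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $\rho\ne0$]
Put
$$
I_N(s)=\frac{N-1}N\Tr\delta(x_1-x_2)\gamma^{(2)}_{\Psi_N(s)}.
$$
By \eqref{eq:mix} and \eqref{eq:delta}, $I_N(s)$ differs from the mean of the same quantity for $\Xi_N(s)$ by $o(1)$, uniformly in $s$. So Lemma \ref{lem:pot} and Fatou's lemma give
\begin{equation}\label{eq:I}
\liminf_{N\to\infty}\frac1{t_N^2}\int_0^{t_N}sI_N(s)\dd s\ge-e_* .
\end{equation}

Next we use the pseudo-conformal law
\begin{equation}\label{eq:pc}
\Tr(p-x/2t)^2\gamma^{(1)}_{\Psi_N(t)}-I_N(t)\le\frac1{4t^2}\Tr x^2\gamma^{(1)}_{\Psi_N(0)}-\frac1{t^2}\int_0^tsI_N(s)\dd s .
\end{equation}
To prove it, first replace $-2\delta$ by a smooth potential $w_\eps$ with compact support and integral $-2$. The usual commutator computation gives
$$
\frac{\rm d}{{\rm d}t}\,t^2\Big\langle\sum_j(p_j-x_j/2t)^2+\hbar\sum_{j<k}w_\eps(x_j-x_k)\Big\rangle=t\,\hbar\Big\langle\sum_{j<k}(2w_\eps+xw_\eps')(x_j-x_k)\Big\rangle .
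$$
Both $w_\eps$ and $2w_\eps+xw'_\eps$ tend to $-2\delta$ as $\eps\to0$. For fixed $N$, the solutions converge in $L^2$ and stay bounded in $H^1$. Hence \eqref{eq:pc} follows from \eqref{eq:delta} and weak lower semicontinuity.

Let $q=p-x/2t_N$. The variance at time zero is bounded, by our assumptions on $\varphi$ and $\Phi$. So \eqref{eq:pc} shows that $\Tr q^2\gamma^{(1)}_{\Psi_N(t_N)}\le C$. Consequently,
$$
\Tr x^2\gamma^{(1)}_{\Psi_N(t_N)}\le Ct_N^2 .
$$

Let $U_N$ be the field constructed in Section \ref{sec:proof0}, modified according to Lemma \ref{lem:field}(ii) before we fix its phase. Then \eqref{eq:U} still holds. By the last bound, the tightness condition of Lemma \ref{lem:rad} holds in probability. By \eqref{eq:I} and \eqref{eq:pc}, the function $w_N=e^{-ix^2/4t_N}U_N$ satisfies
$$
\limsup_{N\to\infty}\E\,\cE(w_N)\le e_* .
$$
On the other hand, $\cE$ is bounded from below on the unit ball of $L^2$. Moreover, the first part of Lemma \ref{lem:rad} gives $\cE(w_N)\ge e_*-o(1)$ in probability. Therefore $\cE(w_N)\to e_*$ in probability.

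In view of \eqref{eq:U} and \eqref{eq:S}, the second part of Lemma \ref{lem:rad} applies. It shows that $r_N:=U_N-S_N$ tends to zero in $L^\infty$ in probability. By Lemma \ref{lem:multi} we then have $\langle S_N,r_N\rangle\to0$. Since $\|U_N\|\to1$, we conclude that
$$
\|r_N\|^2\to1-\sum_j2\eta_j=\rho(\R)
$$
in probability. Finally, \eqref{eq:main} holds because $U_N=S_N+r_N$ is, up to a phase, a classical field for $\Psi_N(t_N)$.
\end{proof}

\end{document}
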